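\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem*{result}{Main result}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sph}{\widehat{\mathbb{C}}}
\newcommand{\full}{[[\Omega]]}
\DeclareMathOperator{\IMG}{IMG}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Tower systems and amenability for linearly repetitive Delone sets and rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we prove that the topological full group of every linearly repetitive Delone set in the plane is amenable. The same holds for every Delone system or $\ZZ^d$-subshift whose complexity satisfies $\liminf p(r)/r^2<\infty$. The proof uses a count of boxes modeled on that of Aliste-Prieto and Coronel. Each level of a tower of covariances carries a boundary term that is bounded independently of the level, and we make the total small by spreading a Gaussian field over many levels. We then apply the same argument to show that the iterated monodromy group of every post-critically finite rational map is amenable. This settles the case left open by Matte Bon, Nekrashevych and Zheng.
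\end{abstract}

\section{Introduction}

A Delone set records the positions of the atoms of an infinite solid. Among the sets without periods, the linearly repetitive ones, introduced by Lagarias and Pleasants \cite{LP}, are the most ordered. They include the sets associated with the Penrose tilings and with all other repetitive self-similar tilings of finite local complexity \cite{Sol}.

An aperiodic set has no translation symmetries, but it has many rearrangements in which each atom moves according to the pattern that it sees within a bounded distance. These form the \emph{topological full group} of the set. In dimension one, the basic theorem about such groups is due to Juschenko and Monod \cite{JM}.

\begin{theorem}\label{thm:JM}
The topological full group of a minimal homeomorphism of the Cantor set is amenable.
\end{theorem}

In the plane this is false: Elek and Monod \cite{EM} constructed a minimal $\ZZ^2$-subshift whose full group contains a free group of rank two. It is then natural to ask whether Theorem \ref{thm:JM} survives for well-ordered planar sets. The test case has been the group of the Penrose tiling, studied by Chornyi, Juschenko and Nekrashevych \cite{CJN}, who left its amenability open. We answer the question for the whole linearly repetitive class. Let $p(r)$ denote the number of patches of radius $r$.

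\begin{result}[\emph{cf.} Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Let $\Omega$ be a Delone system of finite local complexity in $\RR^d$, or a $\ZZ^d$-subshift, such that
\[\liminf_{r\to\infty}\frac{p(r)}{r^2}<\infty.\]
Then the topological full group of $\Omega$ is amenable. In particular, the full group of every linearly repetitive Delone set in $\RR^2$ is amenable.
\end{result}

We assume neither minimality nor aperiodicity. The best earlier criterion in terms of complexity that we know is that of Matte Bon \cite{MB}, who obtained the Liouville property, and hence amenability, for $\ZZ$-subshifts with $p(r)=o(r^2/\log^2 r)$. Aperiodic linearly repetitive sets in the plane lie beyond that rate, since $p(r)\asymp r^2$ for them \cite{Lenz}. The methods of \cite{JNS,JMMS} treat certain $\ZZ^2$-actions, such as those given by two rotations of the circle, by means of a recurrent orbit of singular points.

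The same borderline appears in complex dynamics. A post-critically finite rational map $f$ has an iterated monodromy group $\IMG(f)$, and the amenability of these groups is a well-known problem (see \cite{Nek,BV,JNS}). The strongest result we know is the following theorem of Matte Bon, Nekrashevych and Zheng \cite{MNZ}, which comes from a criterion requiring conformal dimension strictly less than two.

\begin{theorem}\label{thm:MNZ}
If $f$ is a post-critically finite rational map whose Julia set is not the whole sphere, then $\IMG(f)$ is amenable.
\end{theorem}

As a second application of our method, we remove the restriction.

\begin{theorem}\label{thm:IMG}
The iterated monodromy group of every post-critically finite rational map of degree at least two is amenable.
\end{theorem}

Our count of boxes is modeled on the work of Aliste-Prieto and Coronel \cite{AC}. Refining \cite{BBG}, they cut the hull of a linearly repetitive set into boxes at every scale, with a number of boxes that does not grow with the scale, and they prove estimates by charging a boundary term to each level. In the plane, their boxes of size $R$ have $O(R^2)$ floors in total. Let each floor choose a box independently, after a random displacement of order $R$. An element of the full group changes the law of each choice by $O(1/R)$, so the total squared Hellinger distance is $O(1)$. Amenability requires $o(1)$. To gain this, we add to the displacements a correlated Gaussian field built on the levels of a tower of covariances, large enough to absorb the motion of the group. Each level contributes a bounded error, and the errors of distant levels are almost orthogonal. Their average is therefore small.

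Almost invariant product measures were used in \cite{JM,JNS}. The averaging of operators with bounded Hilbert--Schmidt commutators comes from Voiculescu's theory of quasicentral approximate units \cite{Voi}. We also recall, without having been able to consult it, a recent OpenAI preprint that uses correlated noise to obtain a finitely presented simple amenable group from polygon exchanges. No result of it is used here. We claim no priority for the idea of correlating the noise, nor for examples of polygon exchange type such as the Penrose group. The theorems above require no polygonal structure. Our method gives no information on the Liouville property, and it does not reach linearly repetitive sets of dimension three.

The paper is organized as follows. Section \ref{sec:back} contains the background. In Section \ref{sec:towers} we prove the main result, assuming a theorem on boxes and a theorem on random fields. These are proved in Sections \ref{sec:boxes} and \ref{sec:field}, respectively. Section \ref{sec:IMG} contains the proof of Theorem \ref{thm:IMG}.

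\section{Background}\label{sec:back}

We write $B_r(z)$ for the closed ball of radius $r$ about $z$, and $B_r=B_r(0)$. For probability measures, $\|\mu-\mu'\|=\sup_E|\mu(E)-\mu'(E)|$. Hilbert spaces are real. For an operator, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The letter $M$ denotes constants that may change from line to line.

\subsection{Delone systems.}
Fix $\bar r,\bar R>0$ and a finite set of colors. A \emph{Delone set} is a colored subset of $\RR^d$ whose points are at mutual distances at least $\bar r$ and which meets every closed ball of radius $\bar R$. Two Delone sets \emph{agree on} a ball if they have the same colored points in it.

A \emph{Delone system} is a non-empty family $\Omega$ of Delone sets that is translation invariant and closed in the tiling topology. Its \emph{canonical transversal} is $\Omega^0=\{Y\in\Omega\mid 0\in Y\}$. The \emph{$r$-patch} of $Y\in\Omega^0$ is its restriction to $B_r$. We always assume \emph{finite local complexity}, which means that the number $p(r)$ of these patches is finite for every $r$. Then $\Omega^0$ is compact, and the \emph{cylinders}
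\[C_{Y,r}=\{Y'\in\Omega^0\mid Y'\text{ and }Y\text{ agree on }B_r\}\]
form a basis of clopen sets. The hull of a Delone set of finite local complexity is a Delone system. So is the family of translates of the configurations of a $\ZZ^d$-subshift, regarded as colorings of $\ZZ^d$.

A Delone set is \emph{linearly repetitive} if there is $L$ such that, for $r\geq1$, every ball of radius $Lr$ contains the center of a copy of each of its $r$-patches. Counting the points in one such ball gives
\begin{equation}\label{eq:LR}
p(r)=O(r^d).
\end{equation}

\subsection{Full groups and punctures.}
An element $g$ of the \emph{topological full group} $\full$ is a locally constant map $c_g:\Omega^0\to\RR^d$ such that $c_g(Y)\in Y$ and $Y\mapsto gY:=Y-c_g(Y)$ is a bijection of $\Omega^0$. The product is defined by
\[c_{gh}(Y)=c_h(Y)+c_g(hY).\]
The group of homeomorphisms obtained in this way is a quotient of $\full$, and equals it in the aperiodic case. The group $\full$ permutes the points of each $Y\in\Omega$ by $g\cdot u=u+c_g(Y-u)$. Only the identity acts trivially on every $Y$.

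Let $\Psi$ be the countable set of locally constant maps $\psi:\Omega^0\to\RR^d$ such that $\psi(Y)\in Y$. Such a map assigns to each point $u\in Y$ the \emph{puncture} $u+\psi(Y-u)$. The points with a common puncture form a \emph{tile}. The full group acts on $\Psi$ on the right by
\begin{equation}\label{eq:action}
(\psi g)(Y)=c_g(Y)+\psi(gY).
\end{equation}

\begin{lemma}\label{lem:reduction}
Suppose that for every finite symmetric set $S\subseteq\full$ and every $\eps>0$ there is a random $\psi\in\Psi$ such that the laws of $\psi$ and $\psi g$ are at distance at most $\eps$ for all $g\in S$. Then $\full$ is amenable.
\end{lemma}
\begin{proof}
The hypothesis gives an invariant mean on $\Psi$. A group that preserves a mean on a set with amenable point stabilizers is amenable (see e.g. \cite{JM}). If $\psi g=\psi$, then $u$ and $g\cdot u$ have the same puncture, so $g$ preserves every tile. Since $\psi$ is bounded, the tiles have bounded cardinality. Thus the stabilizer of $\psi$ embeds in a power of a finite symmetric group. Such a power is locally finite, hence amenable.
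\end{proof}

\section{Tower systems and random tilings}\label{sec:towers}

\subsection{Boxes with few floors.}
The following theorem plays the role of the bound on the number of boxes in \cite{AC}. Our boxes overlap. Since a system of low complexity may contain large periodic patches, floors are counted modulo local periods. Put $\Theta=d+34$.

\begin{theorem}\label{thm:boxes}
There is $M_1=M_1(d,\bar r,\bar R)$ with the following property. For every $R\geq4\bar R$ there are $Y_1,\dots,Y_t\in\Omega^0$ and subgroups $\Lambda_1,\dots,\Lambda_t$ of $\RR^d$ such that, with $C_i=C_{Y_i,\Theta R}$,
\begin{enumerate}[(i)]
\item the sets $C_i-u$, with $1\le i\le t$ and $u\in Y_i\cap B_R$, cover $\Omega^0$;
\item if $u,u'\in B_{11R}$ and $u-u'\in\Lambda_i$, then $Y_i-u$ and $Y_i-u'$ agree on $B_R$;
\item if $n_i(\rho)$ is the number of cosets of $\Lambda_i$ that meet $Y_i\cap B_\rho$, then
\[\sum_{i=1}^t n_i(10R)\leq M_1\,p((\Theta+2)R).\]
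\end{enumerate}
\end{theorem}
The proof is given in Section \ref{sec:boxes}.

\subsection{Towers of covariances.}\label{sec:cov}
Let $Z$ be either $\RR^d$ or the hyperbolic plane. Fix a Lipschitz function $\vartheta\geq0$ that vanishes on $[1,\infty)$ and is normalized so that $\vartheta(\operatorname{dist}(z,\cdot))^2$ is the density of a probability measure $\kappa_z$ on $Z$. For a tangent vector $\eta$, let $[\eta]=\eta/\max(1,|\eta|)$.

Let $W$ be a finite set, $x\in Z^W$ and $\HH=\bigoplus_{w\in W}T_{x_w}Z$. Given a positive semidefinite operator $K$ on $\HH$ and $\sigma>0$, define a probability measure $\PP(x,K,\sigma)$ on $Z^W$ as follows. Sample a centered Gaussian vector $\xi\in\HH$ with covariance $\sigma^2(I+K)$. Then, independently for each $w$, sample a point with law $\kappa_{z_w}$, where $z_w=\exp_{x_w}[\xi_w]$.

The $w$-th point lies within distance $2$ of $x_w$. The construction commutes with relabelings of $W$ and with isometries applied separately to each coordinate. It also commutes with restriction to a subset of $W$, if $K$ is replaced by its compression.

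Given another $x'\in Z^W$, the \emph{displacement} from $x$ to $x'$ is the vector $b\in\HH$ with $\exp_{x_w}b_w=x'_w$. We identify $T_{x'_w}Z$ with $T_{x_w}Z$ by parallel transport along the geodesic.

Now let $S$ be a finite set. Suppose that for each $n$ we have a finite set $W_n$ and points $x_n$ and $x_n^g$ ($g\in S$) of $Z^{W_n}$. Let $\HH_n$ be the space associated with $x_n$, and let $b_n^g$ be the displacement from $x_n$ to $x_n^g$. A \emph{tower of covariances} is a family of positive semidefinite operators $T_{j,n}$ and $T^g_{j,n}$ on $\HH_n$, defined for $n$ large in terms of the \emph{level} $j$, with the following property. There are $M_0\geq1$, integers $q_j$ and numbers $\eps_j\to0$ such that, for every $j$, every $g\in S$ and all sufficiently large $n$,
\begin{enumerate}[(T.1)]
\item $\|b_n^g\|\leq M_0$, and each coordinate of $b_n^g$ has length at most $1/2$;
\item the operator $\Delta=T^g_{j,n}-T_{j,n}$ has rank at most $q_j$, and $\|\Delta\|\leq\eps_j$ and $\|\Delta\|_2\leq M_0$;
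\item $|\langle b_n^g,y\rangle|\leq M_0\langle y,T_{j,n}y\rangle^{1/2}+\eps_j\|y\|$ for all $y\in\HH_n$;
\item each diagonal block $(T^g_{j,n})_{ww}$ has norm at most $\eps_j$.
\end{enumerate}
The essential point is that $M_0$ does not depend on the level.

\begin{theorem}\label{thm:field}
Given a tower of covariances and $\eps>0$, there are $\sigma,\lambda>0$ and a finite set $\JJ$ of levels such that the operators
\begin{equation}\label{eq:K}
K_n=\frac{\lambda}{\#\JJ}\sum_{j\in\JJ}T_{j,n},\qquad K_n^g=\frac{\lambda}{\#\JJ}\sum_{j\in\JJ}T^g_{j,n}
\end{equation}
satisfy $\|\PP(x_n,K_n,\sigma)-\PP(x_n^g,K_n^g,\sigma)\|\leq\eps$ for all $g\in S$ and all large $n$.
\end{theorem}
The proof is given in Section \ref{sec:field}.

\subsection{The tower of a Delone system.}
For the rest of this section, suppose that $\liminf p(r)/r^2<\infty$ and fix a finite symmetric set $S\subseteq\full$. Choose $a\geq1$ such that, for $g\in S$, we have $|c_g|\leq a$ and $c_g$ depends only on the $a$-patch. Constants may depend on $\Omega$ and $S$.

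Choose $R_n\to\infty$ with $R_n\geq\max(4\bar R,2a)$ and $p((\Theta+2)R_n)\leq MR_n^2$. Apply Theorem \ref{thm:boxes} with $R=R_n$; we often omit the index $n$. For $u\in Y_i\cap B_{10R}$, call $[i,u]=(i,u+\Lambda_i)$ a \emph{floor}. Let $W(\rho)$ be the set of floors that have a representative $u\in B_\rho$. We have $\#W(10R)\leq MR^2$. By the pigeonhole principle, there is $\rho\in[8R,9R]$ such that $W_n=W(\rho)$ and $W_n^+=W(\rho+a)$ satisfy
\begin{equation}\label{eq:layer}
\#W_n^+\leq MR^2,\qquad\#(W_n^+\setminus W_n)\leq MR.
\end{equation}
For each $w\in W_n^+$ choose a representative $(i,u)$ with $|u|$ minimal, and put $Y_w=Y_i-u$.

By Theorem \ref{thm:boxes}(ii), for $g\in S$ the vector $c_g(Y_i-u)$ is the same for all representatives $u\in B_{10R}$ of a floor. Hence the formula $g\cdot[i,u]=[i,g\cdot u]$, for $u\in Y_i\cap B_\rho$, defines a map from $W_n$ to $W_n^+$. The same remark applied to $g^{-1}$ shows that this map is injective. Moreover,
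\begin{equation}\label{eq:agree}
Y_{g\cdot w}\text{ and }gY_w\text{ agree on }B_R.
\end{equation}

The measures $m_n=R_n^{-2}\sum_{w\in W_n}\delta_{Y_w}$ have bounded mass. Passing to a subsequence, we assume that they converge weakly to a finite measure $m$ on $\Omega^0$, which may be zero.

\begin{lemma}
The measure $m$ is invariant under every $g\in S$.
\end{lemma}
\begin{proof}
Let $\varphi$ be locally constant. For large $n$, \eqref{eq:agree} gives
\[\int\varphi\circ g\,dm_n=R^{-2}\sum_{w\in g\cdot W_n}\varphi(Y_w).\]
The set $g\cdot W_n\subseteq W_n^+$ has the same cardinality as $W_n$. By \eqref{eq:layer}, the right-hand side differs from $\int\varphi\,dm_n$ by $O(1/R)$.
\end{proof}

Thus $U_g\varphi=\varphi\circ g$ is an orthogonal operator on $L^2(m)$. For $k\geq1$, let $V_k\subseteq L^2(m)$ be the space of functions of the $ak$-patch, and let $E_k$ be the orthogonal projection onto it. Its kernel is
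\[E_k(Y,Y')=\sum_Q\frac{\mathbf 1_Q(Y)\mathbf 1_Q(Y')}{m(Q)},\]
where $Q$ ranges over the cylinders of radius $ak$ with positive measure. Define
\[F_N=\frac1N\sum_{k=N}^{2N-1}E_k.\]
We use the same letter for the kernel of $F_N$, which is defined everywhere, locally constant and positive semidefinite. The operator $U_gF_NU_g^{-1}$ has kernel $F_N(gY,gY')$.

\begin{lemma}\label{lem:F}
For $g\in S$, the operator $F_N$ fixes each coordinate of $c_g$, and
\[\|U_gF_NU_g^{-1}-F_N\|\leq\frac2N,\qquad\|U_gF_NU_g^{-1}-F_N\|_2\leq\frac{2\sqrt{p(2aN)}}{N}.\]
\end{lemma}
\begin{proof}
The first assertion holds because the coordinates of $c_g$ lie in $V_1$. Put $E_0=0$ and $D_k=E_k-E_{k-1}$. Then $\sum_kD_k=I$ and $F_N=\sum_k\alpha_kD_k$, with $|\alpha_{k+1}-\alpha_k|\leq1/N$. By the choice of $a$, both $U_g$ and its inverse map $V_k$ into $V_{k+1}$. Hence $D_kU_gD_l=0$ when $|k-l|\geq2$, and
\[F_NU_g-U_gF_N=\sum_k(\alpha_{k+1}-\alpha_k)D_{k+1}U_gD_k-\sum_k(\alpha_{k+1}-\alpha_k)D_kU_gD_{k+1}.\]
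In each sum the terms have orthogonal domains and orthogonal ranges, so each sum has norm at most $1/N$. This gives the first inequality. The second follows because the range of $U_gF_NU_g^{-1}-F_N$ lies in $V_{2N}$, whose dimension is at most $p(2aN)$.
\end{proof}

Since $p$ is non-decreasing, we can choose $N_j\to\infty$ with $p(2aN_j)\leq MN_j^2$. Take $Z=\RR^d$, $x_n=0$ and $(x_n^g)_w=-c_g(Y_w)/R_n$. Define operators on $(\RR^d)^{W_n}$ by their $d\times d$ blocks:
\begin{equation}\label{eq:T}
(T_{j,n})_{ww'}=\frac{F_{N_j}(Y_w,Y_{w'})}{R_n^2}I_d,\qquad(T^g_{j,n})_{ww'}=\frac{F_{N_j}(gY_w,gY_{w'})}{R_n^2}I_d.
\end{equation}

\begin{lemma}\label{lem:tower}
The operators \eqref{eq:T} form a tower of covariances.
\end{lemma}
\begin{proof}
We take $\eps_j=3/N_j$ and $q_j=d\,p(2aN_j)$. Fix $j$ and $g$, and write $b=b_n^g$, $T=T_{j,n}$ and $F=F_{N_j}$. We have $\|b\|^2=\int|c_g|^2dm_n\leq M$ and $|b_w|\leq a/R_n$, which gives (T.1). Property (T.4) holds for large $n$ because the kernel $F$ is bounded.

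The kernel $H(Y,Y')=F(gY,gY')-F(Y,Y')$ is constant on each product $Q\times Q'$ of cylinders of radius $2aN_j$. Therefore the matrix $(R_n^{-2}H(Y_w,Y_{w'}))_{w,w'}$ has the same non-zero singular values as
\[\Big(\sqrt{m_n(Q)}\,H(Q,Q')\sqrt{m_n(Q')}\Big)_{Q,Q'}.\]
The latter matrix has size $p(2aN_j)$. As $n\to\infty$, its two norms converge to those of $U_gFU_g^{-1}-F$ on $L^2(m)$. Hence (T.2) follows from Lemma \ref{lem:F} and the choice of $N_j$.

Finally,
\[\|b-Tb\|^2=\int\Big|c_g(Y)-\int F(Y,Y')c_g(Y')\,dm_n(Y')\Big|^2dm_n(Y).\]
All the functions involved are locally constant, so this converges to $\|c_g-Fc_g\|^2_{L^2(m)}=0$. In particular $\langle b,Tb\rangle\leq M$ for large $n$, with $M$ independent of $j$. Property (T.3) now follows from
\[|\langle b,y\rangle|\leq\langle b,Tb\rangle^{1/2}\langle y,Ty\rangle^{1/2}+\|b-Tb\|\,\|y\|.\qedhere\]
\end{proof}

\subsection{Almost invariant random tilings.}
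We can now prove the main result.

\begin{theorem}\label{thm:main}
If $\liminf_{r\to\infty}p(r)/r^2<\infty$, then $\full$ is amenable.
\end{theorem}
\begin{proof}
Fix $S$ as above and $\eps>0$. Apply Theorem \ref{thm:field} to the tower of Lemma \ref{lem:tower}, and fix a large $n$.

\noindent\textbf{Step 1.} Let $K^+$ be the operator on $(\RR^d)^{W_n^+}$ given by the same formulas \eqref{eq:K} and \eqref{eq:T} as $K_n$. Let $v$ have law $\PP(0,K^+,\sigma)$. Define random elements of $(\RR^d)^{W_n}$ by
\[v^0_w=v_w,\qquad v^g_w=v_{g\cdot w}-c_g(Y_w)/R\quad(g\in S).\]
The law of $v^0$ is $\PP(x_n,K_n,\sigma)$. By \eqref{eq:agree} and the injectivity of $w\mapsto g\cdot w$, the law of $v^g$ is $\PP(x_n^g,K_n^g,\sigma)$ when $n$ is large. These two laws are at distance at most $\eps$. All the coordinates of $v^0$ and $v^g$ lie in $B_3$.

\noindent\textbf{Step 2.} Given $z\in(B_3)^{W_n}$, say that a pair $(i,u)$ with $u\in Y_i\cap B_\rho$ is \emph{$z$-selected} if
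\[|u/R-z_{[i,u]}|\leq4.\]
Every pair with $|u|\leq R$ is selected, and every selected pair has $|u|\leq7R$. Order the pairs first by $i$ and then lexicographically by $u$. By Theorem \ref{thm:boxes}(i), each $Y\in\Omega^0$ lies in $C_i-u$ for some selected pair. Take the least such pair and put $\psi_z(Y)=-u$. The sets $C_i-u$ are clopen and finite in number, and $-u\in Y$. Hence $\psi_z\in\Psi$.

\noindent\textbf{Step 3.} We show that $\psi_{v^g}=\psi_{v^0}g$. Fix $Y\in\Omega^0$ and put $c=c_g(Y)$. For every $u$, we have $Y\in C_i-u$ if and only if $gY\in C_i-(u+c)$. Suppose that this holds and that $|u|,|u+c|\leq8R$. Then $Y+u$ agrees with $Y_i$ on $B_{\Theta R}$. Therefore $u\in Y_i$, $c=c_g(Y_i-u)$ and $u+c=g\cdot u$. It follows that
\[u/R-v^g_{[i,u]}=(u+c)/R-v^0_{[i,u+c]}.\]
The restriction on $|u|$ and $|u+c|$ is automatic if either of the two pairs is selected. So $(i,u)\mapsto(i,u+c)$ is a bijection from the $v^g$-selected pairs whose sets contain $Y$ to the $v^0$-selected pairs whose sets contain $gY$. It preserves the order. Consequently $\psi_{v^g}(Y)=c+\psi_{v^0}(gY)$, which is the claim by \eqref{eq:action}.

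By Steps 1 and 3, the laws of $\psi_{v^0}$ and $\psi_{v^0}g$ are at distance at most $\eps$ for all $g\in S$. The conclusion follows from Lemma \ref{lem:reduction}.
\end{proof}

\begin{cor}\label{cor:main}
The topological full group is amenable for
\begin{enumerate}[(i)]
\item the hull of every linearly repetitive Delone set in $\RR^2$;
\item every $\ZZ^d$-subshift that has $O(n^2)$ patterns on the cube of side $n$, for infinitely many $n$.
\end{enumerate}
\end{cor}
\begin{proof}
In case (i) use \eqref{eq:LR}. In case (ii) compare cubes with inscribed balls.
\end{proof}

\section{The construction of the boxes}\label{sec:boxes}

We need the Steinitz lemma in the following form \cite{GS}: finitely many vectors of $\RR^d$, of norm at most $R$ and with sum zero, can be ordered so that all the partial sums have norm at most $dR$.

\begin{proof}[Proof of Theorem \ref{thm:boxes}]
Choose $Y_1,Y_2,\dots$ in $\Omega^0$ successively, for as long as possible, so that
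\begin{equation}\label{eq:greedy}
Y_i\notin C_k-u\quad\text{for all }k<i\text{ and }u\in Y_k\cap B_R.
\end{equation}
Taking $u=0$ shows that the cylinders $C_i$ are distinct, so the process stops. When it stops, (i) holds. Let $\Lambda_i$ be the group generated by
\[\Pi_i=\{s\in B_R\mid Y_i-s\text{ and }Y_i\text{ agree on }B_{\Theta R}\}.\]

\noindent\textbf{Step 1.} We check (ii). Write $u'-u$ as a sum of vectors in $\pm\Pi_i$. Append $22$ copies of $(u-u')/22$, order the resulting family by the Steinitz lemma, and delete the appended vectors. The remaining partial sums have norm at most $(d+22)R$. We obtain a chain from $u$ to $u'$ inside $B_{(d+33)R}$ in which any two consecutive points have the form $z$ and $z+s$, in some order, with $s\in\Pi_i$. Since $B_R(z)\subseteq B_{\Theta R}$, the sets $Y_i-z$ and $Y_i-z-s$ agree on $B_R$. This proves (ii).

\noindent\textbf{Step 2.} We show that $\sum_in_i(R/2)\leq p((\Theta+2)R)$. Let $k\leq i$, $u\in Y_i\cap B_{R/2}$ and $u'\in Y_k\cap B_{R/2}$. Suppose that $Y_i-u$ and $Y_k-u'$ agree on $B_{(\Theta+2)R}$, and put $s=u'-u\in B_R$. Then $Y_i$ and $Y_k-s$ agree on $B_{(\Theta+1)R}$. Hence $s\in Y_k$ and $Y_i\in C_k-s$. By \eqref{eq:greedy} we have $k=i$, and then $s\in\Pi_i$. Thus representatives in $B_{R/2}$ of different floors have different $(\Theta+2)R$-patches, as required.

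\noindent\textbf{Step 3.} We show that $n_i(10R)\leq M n_i(R/2)$, which gives (iii). Cover $B_{10R}$ by a bounded number of balls $B_{R/4}(z)$, and fix one of them. For each $u\in Y_i\cap B_{10R}\cap B_{R/4}(z)$ choose $y(u)\in Y_i$ within distance $\bar R$ of $u-z$. Then $y(u)\in B_{R/2}$.

Suppose that $y(u)-y(u')=s\in\Lambda_i$. Then $u'+s$ is within distance $2\bar R$ of $u$. It lies in $B_{11R}$, so it belongs to $Y_i$ by (ii). Hence the coset of $u'$ is the coset of one of the boundedly many points of $Y_i\cap B_{2\bar R}(u)$. So each coset of a point $y(u)$ accounts for a bounded number of cosets of points $u$. Summing over the balls completes the proof.
\end{proof}

\section{Random field induced by a tower}\label{sec:field}

We use the notation of Section \ref{sec:cov}. Theorem \ref{thm:field} will follow from the next estimate.

\begin{prop}\label{prop:compare}
There is $M_2$, depending only on $Z$ and $\vartheta$, with the following property. Let $b$ be the displacement from $x$ to $x'$, and let $K$ and $K'$ be positive semidefinite operators on $\HH$. If $|b_w|\leq1/2$ and $\|K'_{ww}\|\leq1$ for all $w$, then
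\[\|\PP(x,K,\sigma)-\PP(x',K',\sigma)\|\leq\|K-K'\|_2+\frac{\langle b,(I+K)^{-1}b\rangle^{1/2}}{\sigma}+M_2\,\sigma\|b\|.\]
\end{prop}

We first prove two standard lemmas. Let $\mathcal N(b,\Sigma)$ be the Gaussian law with mean $b$ and covariance $\Sigma$.

\begin{lemma}\label{lem:gauss}
With $\Sigma=I+K$ and $\Sigma'=I+K'$,
\[\|\mathcal N(0,\sigma^2\Sigma)-\mathcal N(b,\sigma^2\Sigma')\|\leq\|K-K'\|_2+\sigma^{-1}\langle b,\Sigma^{-1}b\rangle^{1/2}.\]
\end{lemma}
\begin{proof}
The relative entropy of $\mathcal N(b,\sigma^2\Sigma)$ with respect to $\mathcal N(0,\sigma^2\Sigma)$ is $\langle b,\Sigma^{-1}b\rangle/(2\sigma^2)$. Put $\Delta=K'-K$. The two relative entropies between $\mathcal N(b,\sigma^2\Sigma)$ and $\mathcal N(b,\sigma^2\Sigma')$ add up to
\[\tfrac12\tr\big(\Sigma^{-1}\Sigma'+\Sigma'^{-1}\Sigma-2I\big)=\tfrac12\tr\big(\Sigma^{-1}\Delta\,\Sigma'^{-1}\Delta\big)\leq\tfrac12\|\Delta\|_2^2,\]
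because $\Sigma,\Sigma'\geq I$. Now apply Pinsker's inequality twice.
\end{proof}

\begin{lemma}\label{lem:product}
For $z,z'\in Z^W$,
\[\Big\|\bigotimes_w\kappa_{z_w}-\bigotimes_w\kappa_{z'_w}\Big\|^2\leq M\sum_w\operatorname{dist}(z_w,z'_w)^2.\]
\end{lemma}
\begin{proof}
Let $A_w$ be the inner product of the square roots of the densities of $\kappa_{z_w}$ and $\kappa_{z'_w}$. These square roots are supported in unit balls and differ pointwise by at most $M\operatorname{dist}(z_w,z'_w)$. Hence $1-A_w\leq M\operatorname{dist}(z_w,z'_w)^2$. By the Cauchy--Schwarz inequality, the left-hand side of the statement is at most $1-\prod_wA_w^2$, which is at most $2\sum_w(1-A_w)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare}]
Let $\xi$ have law $\mathcal N(0,\sigma^2(I+K'))$, and put
\[z_w=\exp_{x_w}[\xi_w+b_w],\qquad z'_w=\exp_{x'_w}[\xi_w].\]
The average of $\bigotimes\kappa_{z'_w}$ is $\PP(x',K',\sigma)$. By Lemma \ref{lem:gauss}, the distance from the average of $\bigotimes\kappa_{z_w}$ to $\PP(x,K,\sigma)$ is bounded by the first two terms of the statement. We claim that
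\begin{equation}\label{eq:bilinear}
\operatorname{dist}(z_w,z'_w)\leq M|b_w|\,|\xi_w|.
\end{equation}
If $|\xi_w|\leq1/2$, the brackets have no effect. Then $z_w$ and $z'_w$ are smooth functions of $(b_w,\xi_w)$ on a compact set, and they coincide when $b_w=0$ and when $\xi_w=0$. This gives \eqref{eq:bilinear}. If $|\xi_w|>1/2$, both points are within $M|b_w|$ of $\exp_{x_w}[\xi_w]$, which again gives \eqref{eq:bilinear}. The constants are uniform because $Z$ is homogeneous.

Since $\mathbb E|\xi_w|^2\leq2\sigma^2\dim Z$, Lemma \ref{lem:product} and \eqref{eq:bilinear} bound the distance between the two averages by
\[M\,\mathbb E\Big(\sum_w|b_w|^2|\xi_w|^2\Big)^{1/2}\leq M_2\,\sigma\|b\|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}]
Choose $\sigma$, then $\lambda$, and then an integer $J$, so that
\begin{equation}\label{eq:choice}
M_2M_0\sigma\leq\frac\eps3,\qquad\frac1\sigma\Big(\frac{2M_0^2}\lambda\Big)^{1/2}\leq\frac\eps3,\qquad\lambda\Big(\frac{M_0^2+1}J\Big)^{1/2}\leq\frac\eps3.
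\end{equation}
Since $\eps_j\to0$, we can choose successively $J$ levels, forming a set $\JJ$, such that for $j,k\in\JJ$,
\[\eps_j\leq\min\big(1/\lambda,\,M_0/\sqrt\lambda\big),\qquad q_j\eps_j\eps_k\leq1/J\quad\text{if }j<k.\]
Take $n$ so large that (T.1)--(T.4) hold at all these levels. Fix $g\in S$ and write $b=b_n^g$. By (T.1) and (T.4), Proposition \ref{prop:compare} applies to $K_n$ and $K_n^g$. Its third term is at most $\eps/3$.

Put $\Delta_j=T^g_{j,n}-T_{j,n}$. By (T.2), for $j<k$ in $\JJ$ we have $|\tr(\Delta_j\Delta_k)|\leq q_j\eps_j\eps_k\leq1/J$. Hence
\[\|K_n^g-K_n\|_2^2\leq\frac{\lambda^2}{J^2}\big(JM_0^2+J\big),\]
and the first term is at most $\eps/3$ by \eqref{eq:choice}.

By (T.3), for $j\in\JJ$ and $y\in\HH_n$,
\[2\langle b,y\rangle-\|y\|^2-\lambda\langle y,T_{j,n}y\rangle\leq\frac{M_0^2}\lambda+\eps_j^2\leq\frac{2M_0^2}\lambda.\]
Averaging over $j$ and taking $y=(I+K_n)^{-1}b$, we obtain $\langle b,(I+K_n)^{-1}b\rangle\leq2M_0^2/\lambda$. So the second term is also at most $\eps/3$.
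\end{proof}

\section{Iterated monodromy groups of rational maps}\label{sec:IMG}

Let $f$ be a rational map of degree $D\geq2$ whose post-critical set $P_f$ is finite, and fix $t\in\sph\setminus P_f$. The group $\IMG(f)$ is the image of $\pi_1(\sph\setminus P_f,t)$ under its monodromy action on $\bigsqcup_nf^{-n}(t)$. By Theorem \ref{thm:MNZ}, we may assume that the Julia set is the whole sphere, so that no critical point is periodic. The levels of our tower will be the sets $f^{-j}(t)$. Conformality takes the place of the bound on the number of floors.

\subsection{Lifts of the inverse branches.}
We recall the canonical orbifold of $f$ (see \cite[\S19 and Appendix E]{Mil}). Let $\nu(x)$ be the least common multiple of the local degrees of the iterates $f^n$ at the preimages of $x$. This number is finite, and it exceeds $1$ exactly on $P_f$. There is a regular branched covering $\pi:Z\to\sph$ with local degree $\nu(\pi z)$ at $z$, where $Z$ is $\mathbb C$ or the disk $\DD$. Its deck group $\Gamma$ is a discrete cocompact group of isometries.

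Let $\LL_n$ be the set of holomorphic maps $h:Z\to Z$ with $f^n\circ\pi\circ h=\pi$. For every $x\in\sph$, the product of $\nu(x)$ and the local degree of $f^n$ at $x$ divides $\nu(f^nx)$. The monodromy theorem therefore gives the following lifting property:
\begin{equation}\label{eq:lift}
\text{if }f^n(\pi y)=\pi z\notin P_f,\text{ then }h(z)=y\text{ for exactly one }h\in\LL_n.
\end{equation}
Fix $o\in\pi^{-1}(t)$. By \eqref{eq:lift}, $\Gamma$ acts freely on $\LL_n$ by post-composition, and $h\mapsto\pi h(o)$ identifies $\Gamma\backslash\LL_n$ with $f^{-n}(t)$. Let $W_n\subseteq\LL_n$ be a set of representatives. Also by \eqref{eq:lift}, each element of $\LL_{j+k}$ factors as $h'h$ with $h\in\LL_j$ and $h'\in\LL_k$, uniquely up to replacing $(h',h)$ by $(h'\gamma^{-1},\gamma h)$ with $\gamma\in\Gamma$. In particular, the maps $h'h$ with $h'\in W_k$ and $h\in W_j$ represent each class of $\Gamma\backslash\LL_{j+k}$ once.

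A loop at $t$ lifts to a path from $o$ to a point $go$, and every $g\in\Gamma$ arises in this way. The monodromy of the loop sends $\pi h(o)$ to $\pi h(go)$. Hence $\IMG(f)$ is the quotient of $\Gamma$ by the kernel of its action on $\bigsqcup_n\Gamma\backslash\LL_n$ by pre-composition. If $Z=\mathbb C$, then $\Gamma$ is virtually abelian and we are done. From now on $Z=\DD$, with the metric $2|dz|/(1-|z|^2)$.

No $h\in\LL_1$ is an automorphism of $\DD$. Otherwise $f$ would preserve the orbifold metric locally, which is impossible for a map of degree $D\geq2$ on a surface of finite area. By the Schwarz--Pick lemma, the continuous $\Gamma$-invariant function $z\mapsto\max_{h\in W_1}\|dh_z\|$ is less than $1$ everywhere. Hence there is $\theta<1$ such that
\begin{equation}\label{eq:contract}
\|dh_z\|\leq\theta^n\quad\text{for all }h\in\LL_n\text{ and }z\in\DD.
\end{equation}

Fix a finite set $S\subseteq\Gamma$ and $\varrho\geq1$ with $\operatorname{dist}(o,go)\leq\varrho$ for all $g\in S$. Put
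\[\ell(h,z)=\sup\{\|dh_x\|\mid x\in B_{\varrho+1}(z)\}.\]
Constants may depend on $f$ and $\varrho$. The next lemma is the bound that is uniform in the level.

\begin{lemma}\label{lem:area}
For all $k\geq0$ and $z\in\DD$, we have $\sum_{h\in W_k}\ell(h,z)^2\leq M$.
\end{lemma}
\begin{proof}
Let $B=B_{\varrho+2}(z)$, and let $dA$ be hyperbolic area. Given $x\in B_{\varrho+1}(z)$, use isometries to arrange that $x=h(x)=0$. Then $\|dh_x\|=|h'(0)|$, and $\|dh\|^2dA$ dominates $|h'|^2$ times Euclidean area. The mean value inequality gives $\ell(h,z)^2\leq M\int_B\|dh\|^2dA$.

Let $\mu$ be the orbifold area on $\sph$, which is finite. By the change of variables formula,
\[\sum_{h\in W_k}\int_B\|dh\|^2dA=\int_{\sph}\#\{(x,h)\in B\times W_k\mid\pi h(x)=y\}\,d\mu(y).\]
If $\pi h(x)=y$, then $\pi x=f^k(y)$. The ball $B$ contains a bounded number of points of each $\Gamma$-orbit. When $f^k(y)\notin P_f$, each such point $x$ determines $h\in W_k$ by \eqref{eq:lift}. So the integrand is bounded almost everywhere, uniformly in $k$ and $z$.
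\end{proof}

We denote parallel transport along a geodesic by $\mathsf P$.

\begin{lemma}\label{lem:taylor}
Let $h:\DD\to\DD$ be holomorphic, let $\delta=\operatorname{dist}(z,z')\leq\varrho$, and let $\tau\in T_{z'}\DD$. Then
\begin{align}
|\mathsf P\,dh_{z'}\tau-dh_z\,\mathsf P\tau|&\leq M\ell(h,z)\,\delta\,|\tau|,\label{eq:taylor1}\\
|\exp_{h(z)}^{-1}h(z')-dh_z\exp_z^{-1}z'|&\leq M\ell(h,z)\,\delta^2,\label{eq:taylor2}
\end{align}
where the transports end at $h(z)$ and $z$, respectively.
\end{lemma}
\begin{proof}
Arrange that $z=h(z)=0$, and put $\ell=\ell(h,z)$. Then $|h'|\leq M\ell$ on the hyperbolic ball $B_{\varrho+1}(0)$. By Cauchy's estimate, $|h''|\leq M\ell$ on $B_\varrho(0)$. Thus
\[h'(z')=h'(0)+O(\ell\delta),\qquad h(z')=h'(0)z'+O(\ell\delta^2).\]
Also $|h(z')|\leq|z'|\leq\delta$ by the Schwarz lemma. In Euclidean coordinates, transport from $x$ to $0$ is multiplication by $(1-|x|^2)^{-1}$, and $\exp_0^{-1}x=x\operatorname{artanh}(|x|)/|x|$. For $x=z'$ and $x=h(z')$, both scalar factors are $1+O(\delta^2)$. The two estimates follow.
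\end{proof}

\subsection{The tower of a rational map.}
Let $\mathcal Z_n$ be the space of maps $\phi:\LL_n\to\DD$ such that $\phi(\gamma h)=\gamma\phi(h)$ for all $\gamma\in\Gamma$. Restriction to $W_n$ identifies it with $\DD^{W_n}$. The group $\Gamma$ acts on it isometrically by $(g\phi)(h)=\phi(hg)$. Put
\[x_n(h)=h(o),\qquad x_n^g=gx_n,\quad\text{so that}\quad x_n^g(h)=h(go).\]
The space $\HH_n$ consists of the equivariant families of vectors $\xi(h)\in T_{h(o)}\DD$, with $\|\xi\|^2=\sum_{h\in W_n}|\xi(h)|^2$. For $g\in S$, define an orthogonal operator $U_n^g$ on $\HH_n$ by
\[(U_n^g\xi)(h)=\mathsf P\,\xi(hg),\]
with transport from $h(go)$ to $h(o)$. By the naturality of the construction in Section \ref{sec:cov},
\begin{equation}\label{eq:push}
g_*\PP(x_n,K,\sigma)=\PP\big(x_n^g,\,U_n^gK(U_n^g)^{-1},\,\sigma\big).
\end{equation}

For $j\leq n$, define the transition operator $A_{j,n}:\HH_j\to\HH_n$ by
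\[(A_{j,n}\tau)(h'h)=dh'_{h(o)}\,\tau(h),\qquad h\in\LL_j,\ h'\in\LL_{n-j}.\]
It is well defined because $\tau$ is equivariant. Set
\[T_{j,n}=A_{j,n}A_{j,n}^*,\qquad T^g_{j,n}=U_n^g\,T_{j,n}\,(U_n^g)^{-1}.\]

\begin{lemma}\label{lem:towerIMG}
These operators form a tower of covariances.
\end{lemma}
\begin{proof}
Fix $g\in S$ and write $A=A_{j,n}$. For $h\in\LL_j$, put $\delta(h)=\operatorname{dist}(h(o),h(go))=|b_j^g(h)|$. We have $\delta(h)\leq\varrho\,\ell(h,o)$. By \eqref{eq:contract} and Lemma \ref{lem:area},
\begin{equation}\label{eq:delta}
\delta(h)\leq\varrho\theta^j,\qquad\sum_{h\in W_j}\delta(h)^2\leq M.
\end{equation}
Applied at level $n$, this gives (T.1). Lemma \ref{lem:area} also gives $\|A\|\leq M$.

Put $G=U_n^gA-AU_j^g$. For $h\in W_j$ and $h'\in W_{n-j}$,
\[(G\tau)(h'h)=\mathsf P\,dh'_{h(go)}\tau(hg)-dh'_{h(o)}\,\mathsf P\tau(hg).\]
Apply \eqref{eq:taylor1} to $h'$, and sum over $h'$ using Lemma \ref{lem:area} at the point $h(o)$. We obtain
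\[\|G\tau\|^2\leq M\sum_{h\in W_j}\delta(h)^2|\tau(hg)|^2.\]
By \eqref{eq:delta}, $\|G\|\leq M\theta^j$ and $\|G\|_2\leq M$. Since $U_n^gA=AU_j^g+G$ and $U_j^g$ is orthogonal,
\[T^g_{j,n}-T_{j,n}=G(AU_j^g)^*+(AU_j^g)G^*+GG^*.\]
This operator has norm at most $M\theta^j$ and Hilbert--Schmidt norm at most $M$. Its rank is at most $2\dim\HH_j=4D^j$. So (T.2) holds, with $\eps_j$ a large multiple of $\theta^j$.

In the same way, \eqref{eq:taylor2} gives
\[\|b_n^g-Ab_j^g\|^2\leq M\sum_{h\in W_j}\delta(h)^4\leq M\theta^{2j}.\]
Since $|\langle Ab_j^g,y\rangle|\leq\|b_j^g\|\,\|A^*y\|$ and $\|A^*y\|^2=\langle y,T_{j,n}y\rangle$, property (T.3) follows.

Finally, the diagonal block of $AA^*$ at $h'h$ is $dh'_{h(o)}(dh'_{h(o)})^*$. Its norm is at most $\theta^{2(n-j)}$ by \eqref{eq:contract}. Conjugation by $U_n^g$ permutes these blocks isometrically, so (T.4) holds for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:IMG}]
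As explained above, we may assume that the Julia set is the whole sphere and that $Z=\DD$. Let $S\subseteq\Gamma$ be finite and let $\eps>0$. Theorem \ref{thm:field}, Lemma \ref{lem:towerIMG} and \eqref{eq:push} give an integer $n$ and a probability measure $\PP$ on $\mathcal Z_n$ with $\|g_*\PP-\PP\|\leq\eps$ for all $g\in S$.

Let $\Gamma_n$ be the quotient of $\Gamma$ by the subgroup of those $g$ such that $hg=h$ for all $h\in\LL_n$. By the factorization of lifts, such a $g$ acts trivially on $\Gamma\backslash\LL_k$ for $k\geq n$, and hence for all $k$. So $\IMG(f)$ is a quotient of $\Gamma_n$.

The group $\Gamma_n$ acts on $\mathcal Z_n=\DD^{W_n}$ as a subgroup of $\Gamma^{W_n}\rtimes\operatorname{Sym}(W_n)$, so this action is proper. Associate with each $\phi\in\mathcal Z_n$ the uniform measure on the finite set of $\gamma\in\Gamma_n$ that minimize the distance from $\phi$ to $\gamma x_n$. This assignment is Borel and equivariant. Integrate it with respect to $\PP$ and project to $\IMG(f)$. The result is a probability measure on $\IMG(f)$ that is moved by at most $\eps$ by each element of $S$. Since $S$ and $\eps$ are arbitrary, $\IMG(f)$ is amenable by Reiter's criterion.
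\end{proof}

\end{document}
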